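\documentclass[a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb, amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\title[Non-uniqueness of hyperfinite TLJ subfactors]{Hyperfinite Temperley--Lieb--Jones subfactors are not determined by their index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\PSL}{PSL}
\newcommand{\ot}{\otimes}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Mat}{\mathbb{M}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\QG}{\mathbb{G}}
\newcommand{\HS}{\mathrm{HS}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
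\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{quest}[thm]{Question}

\begin{document}

\begin{abstract}
For every integer $n\geq 5$ we construct a continuum of pairwise non-isomorphic subfactors of the hyperfinite $\mathrm{II}_1$ factor with index $n$ and Temperley--Lieb--Jones standard invariant. This answers the uniqueness problem for hyperfinite $A_\infty$ subfactors in the negative. It also lowers from $6$ to $5$ the least index at which the standard invariant is known not to classify irreducible hyperfinite subfactors. The examples come from infinite tensor products of magic unitaries associated with copies of the dual of the modular group inside the quantum permutation group. We classify them, together with all their amplifications, up to isomorphism.
\end{abstract}

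\maketitle

\section{Introduction}

A fundamental theorem of Popa states that an amenable finite index subfactor of the hyperfinite $\mathrm{II}_1$ factor $R$ is determined by its standard invariant (\cite{Popa94}). For such subfactors, classification becomes an algebraic problem, which has been solved for small values of the Jones index (see \cite{JMS}, \cite{IMPPS}). Every standard invariant contains the algebras generated by the Jones projections (\cite{Jones83}). When it contains nothing else, the subfactor is called a \emph{Temperley--Lieb--Jones} (TLJ) \emph{subfactor}. Above index $4$ this means that the principal graph is $A_\infty$, and the invariant is not amenable.

Non-hyperfinite TLJ subfactors exist at every index greater than $4$ (\cite{Popa93}). In the hyperfinite case there are two long-standing problems (see the discussions in \cite{JMS} and \cite{BV}). The first is to decide at which indices TLJ subfactors of $R$ exist. Examples have been obtained from commuting squares, first at index $\|E_{10}\|^2$ (see \cite{Haagerup}) and recently at several further small indices by Bisch and C\'aceres (\cite{BC}). The second is to decide whether such a subfactor, when it exists, is \emph{unique} up to isomorphism.

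Here we address the second problem. Non-uniqueness is known for some other standard invariants. Bisch, Nicoara and Popa found a continuum of irreducible hyperfinite subfactors of index $6$ sharing a standard invariant with property (T) (\cite{BNP}). Brothier and Vaes found unclassifiably many with standard invariant $A_3*D_4$, also of index $6$ (\cite{BV}). Both constructions start from an outer action of a discrete group on $R$ and produce inclusions with an intermediate subfactor. They therefore reach neither the TLJ invariant nor the index $5$. To the best of our knowledge, no two non-isomorphic hyperfinite TLJ subfactors of equal index were known, and neither were two non-isomorphic irreducible hyperfinite subfactors of index less than $6$ with equal standard invariants. Our main result provides both.

\begin{thmx}\label{thmA}
For every integer $n\geq 5$ there is a TLJ subfactor $N\subset M$ of index $n$, with $M\cong R$, whose amplifications $(N\subset M)^t$, $t>0$, are pairwise non-isomorphic. In particular, $R$ has a continuum of pairwise non-isomorphic irreducible subfactors with index $n$ and principal graph $A_\infty$.
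\end{thmx}

Amplification is not the only source of non-uniqueness. Fix once and for all a sequence of primes $(p_m)_{m\in\N}$ such that
\begin{equation}\label{eq:primes}
p_m>4\,\Pi_{m-1}^5,\qquad\text{where } \Pi_0:=1,\quad \Pi_k:=p_1\cdots p_k .
\end{equation}
Given $n$, call a set $S\subset\N$ \emph{admissible} if it contains infinitely many intervals of $n!$ consecutive integers. There is a continuum of admissible sets, even modulo finite sets.

\begin{thmx}\label{thmB}
Let $n\geq 5$. With every admissible set $S$ one can associate a hyperfinite TLJ subfactor $N_S\subset M_S$ of index $n$ so that the following holds. For admissible $S,S'$ and $t>0$, we have $(N_S\subset M_S)^t\cong(N_{S'}\subset M_{S'})$ if and only if $S\triangle S'$ is finite and
\[
t=\prod_{m\in S'\setminus S}p_m\ \prod_{m\in S\setminus S'}p_m^{-1}.
\]
\end{thmx}

Our construction has a parallel in the work of Freslon, Gerontogiannis and Skalski on quantum isometries of Cuntz--Krieger algebras. Their proof of ergodicity for the Cuntz algebra combines two devices (\cite[Subsections 5.3 and 5.4]{FGS}). One is averaging over a \emph{quantum gauge subgroup}, which is the dual of a free group. The other is a model in which consecutive letters of a word are represented by magic unitaries on distinct legs of an infinite tensor product. We borrow the notion of a gauge subgroup: each leg of our tensor product carries a finite dimensional representation of a gauge subgroup of the quantum permutation group $\Sym_n^+$, namely of a copy of the dual of $\Z_2*\Z_3=\PSL_2(\Z)$. This choice has two effects.

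\begin{enumerate}
\item Tracing out a distant leg is almost the same as averaging over the corresponding gauge subgroup. These subgroups together generate $\Sym_n^+$, so only the Temperley--Lieb elements survive in the standard invariant.
\item The modular group has finite quotients which are expanders and have no small non-trivial representations. Taking the legs from these quotients, we can recover the sizes of the legs from the abstract subfactor.
\end{enumerate}

Infinite tensor products of biunitary matrices are a classical source of subfactors, and their relation to quantum groups is due to Banica (\cite{Banica98}, see also \cite{Vaes}). The mere existence of hyperfinite TLJ subfactors of integer index can be extracted from these works and from the generation theorems of \cite{Banica21} and \cite{BCF}, and we do not claim it as new. Our contribution is the rigidity in (2) and its compatibility with (1). It is close in spirit to the rigidity of profinite group actions with spectral gap (\cite{AE}, \cite{Ioana}). The idea of distinguishing the amplifications of a single subfactor comes from \cite{BNP}.

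The same rigidity sets our examples apart from those obtained by the usual method.

\begin{thmx}\label{thmC}
For every admissible $S$ and every free ultrafilter $\omega$ we have $M_S'\cap N_S^\omega=\C1$. Moreover, $N_S\subset M_S$ cannot be obtained by iterating the basic construction on a connected non-degenerate commuting square of finite dimensional algebras.
\end{thmx}

The paper is organised as follows. Section \ref{sec:prelim} collects the known results that we use. In Section \ref{sec:model} we describe the tensor product model and the gauge subgroups, and define $N_S\subset M_S$. Section \ref{sec:main} contains the proof of Theorem \ref{thmB}, which is the combination of Theorems \ref{thm:TLJ} and \ref{thm:class}; Theorem \ref{thmA} is the case $S=S'=\N$. In Section \ref{sec:properties} we prove Theorem \ref{thmC} (Propositions \ref{prop:gap} and \ref{prop:square}) and indicate what remains open.

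\section{Preliminaries}\label{sec:prelim}

Throughout, $n\geq5$ is a fixed integer and $\N=\{1,2,\ldots\}$. We write $\Mat_d$ for the algebra of complex $d\times d$ matrices, $\Tr$ for the usual trace and $\tr$ for the normalised one. The trace norm and the Hilbert--Schmidt norm defined by $\Tr$ are denoted by $\|\cdot\|_1$ and $\|\cdot\|_{\HS}$. In a tracial von Neumann algebra $(M,\tau)$ we put $\|x\|_2=\tau(x^*x)^{1/2}$. The symbol $E_A$ stands both for the trace preserving conditional expectation onto a subalgebra $A$ and for the corresponding projection on $L^2(M)$.

\subsection{Subfactors}

We refer to \cite{Jones83} and \cite{JS} for the following facts. Let $N\subset M$ be an inclusion of $\mathrm{II}_1$ factors of finite index at least $4$, with Jones tower $N\subset M\subset M_1\subset\cdots$ and Jones projections $e_j\in M_j$. The algebra $TL_{j+1}$ generated by $1,e_1,\ldots,e_j$ is contained in $N'\cap M_j$, and its dimension is the Catalan number $c_{j+1}$. The subfactor is \emph{TLJ} if $N'\cap M_j=TL_{j+1}$ for all $j$. We have
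\[
N'\cap M_{2r-1}\cong\End_{N\text{-}N}\big(L^2(M)^{\ot_N r}\big),\qquad r\in\N,
\]
and $E_{M_j}(TL_{j+2})=TL_{j+1}$. Hence $N\subset M$ is TLJ as soon as
\begin{equation}\label{eq:criterion}
\dim\End_{N\text{-}N}\big(L^2(M)^{\ot_N r}\big)=c_{2r}\qquad\text{for all } r\in\N .
\end{equation}

Two subfactors are \emph{isomorphic} if some isomorphism of the larger factors maps one smaller factor onto the other. For $t>0$, the \emph{amplification} $(N\subset M)^t$ is the inclusion $q(N\ot\Mat_l)q\subset q(M\ot\Mat_l)q$, where $q\in N\ot\Mat_l$ is a projection with $(\tau\ot\Tr)(q)=t$. Its isomorphism class depends only on $t$, and amplifying by $t$ and then by $t'$ is the same as amplifying by $tt'$. Amplification preserves hyperfiniteness, the index and the standard invariant.

\subsection{Quantum permutation groups}

A \emph{magic unitary} over a unital $C^*$-algebra $Q$ is a matrix $v=(v_{ij})\in\Mat_n\ot Q$ of projections in which each row and each column is a partition of unity. We write $v^{\ot r}\in\Mat_n^{\ot r}\ot Q$ for the unitary with entries $v_{i_1j_1}\cdots v_{i_rj_r}$. The quantum permutation group $\Sym_n^+$ of Wang (\cite{Wang}) is defined by the universal magic unitary $u$. Set
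\[
\mathcal F_r:=\{Y\in\Mat_n^{\ot r}: Y\ot1\text{ commutes with }u^{\ot r}\}.
\]
By \cite{Banica99} we have $\dim\mathcal F_r=c_{2r}$. By universality, $\mathcal F_r\ot1$ commutes with $v^{\ot r}$ for every magic unitary $v$.

The quantum subgroup \emph{topologically generated} by a family of quantum subgroups of $\Sym_n^+$ is the smallest one containing all of them. Its intertwiner spaces are the intersections of the intertwiner spaces of the members of the family (see \cite{BCV}, \cite{BCF}). For $m\leq n$ we view $\Sym_m^+$ inside $\Sym_n^+$ as the quantum permutations of the first $m$ points.

\begin{thm}\label{thm:generation}
The following statements hold.
\begin{enumerate}[(i)]
\item \textup{(\cite{Banica21})} The only quantum subgroups of $\Sym_5^+$ containing the permutation group $\Sym_5$ are $\Sym_5$ and $\Sym_5^+$.
\item \textup{(\cite{BCF})} For $m\geq6$, $\Sym_m^+$ is topologically generated by $\Sym_m$ and $\Sym_{m-1}^+$.
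\end{enumerate}
\end{thm}

Part (i) rests on the classification of standard invariants of index $5$ in \cite{IMPPS}.

\subsection{The modular group}

Let $\Gamma=\PSL_2(\Z)=\langle a,b\mid a^2=b^3=e\rangle$. For a prime $p\geq5$, let $G_p=\PSL_2(\F_p)$, viewed as a quotient of $\Gamma$. The first statement below is a consequence of Selberg's theorem (see \cite[Chapter 4]{Lubotzky}). The second is due to Frobenius (see \cite[Section 3.5]{DSV}).

\begin{thm}\label{thm:selberg}
The following statements hold.
\begin{enumerate}[(i)]
\item There is $\kappa>0$ such that for every prime $p\geq5$, every unitary representation $\pi$ of $G_p$ and every vector $\xi$ orthogonal to the invariant vectors,
\[
\|\pi(a)\xi-\xi\|^2+\|\pi(b)\xi-\xi\|^2\geq\kappa\|\xi\|^2 .
\]
\item Every non-trivial irreducible representation of $G_p$ has dimension at least $(p-1)/2$.
\end{enumerate}
\end{thm}

Let $\rho_p:G_p\to U(p)$ be the Steinberg representation, that is, the representation on functions of mean zero on the projective line over $\F_p$. It is irreducible because the action on the projective line is doubly transitive. A non-trivial element of $G_p$ has at most two fixed points, so the character of $\rho_p$ is bounded by $1$ away from the identity. Consequently,
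\begin{equation}\label{eq:character}
\lim_{p\to\infty}\tr\rho_p(g)=0,\qquad g\in\Gamma\setminus\{e\}.
\end{equation}

\section{Subfactors from magic unitaries}\label{sec:model}

We first associate an inclusion of tracial von Neumann algebras with an arbitrary sequence of magic unitaries over matrix algebras. We then specify the sequences that we will use.

\subsection{The tensor product model}

For $m\in\N$, let $Q_m$ be a full matrix algebra and $v^m$ a magic unitary over $Q_m$. Assume that $Q_m\neq\C$ for infinitely many $m$. Equip $\C^n$ with the uniform trace and denote its minimal projections by $\delta_1,\ldots,\delta_n$. Put
\[
A_0:=\C,\qquad A_k:=Q_1\ot\cdots\ot Q_k,\qquad B_k:=A_k\ot\C^n ,
\]
and identify $A_k$ with $A_k\ot1\subset B_k$. Define
\begin{equation}\label{eq:embedding}
B_{k-1}\to B_k,\qquad x\ot\delta_i\mapsto\sum_{j=1}^n x\ot v^k_{ij}\ot\delta_j .
\end{equation}
The column relations of $v^k$ show that this is a unital $*$-homomorphism extending the inclusion $A_{k-1}\subset A_k$. The row relations show that $E_{A_k}$ sends the right hand side to $\frac1n x\ot1$. Thus \eqref{eq:embedding} preserves the traces and is compatible with the conditional expectations.

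Let $N\subset M$ be the von Neumann algebras generated by $\bigcup_kA_k\subset\bigcup_kB_k$ in the tracial GNS representation. Both are hyperfinite, $N$ is a $\mathrm{II}_1$ factor, and $E_N(B_k)=A_k$.

Let $f_i\in M$ be the projection $\delta_i\in B_0$. Inside $B_k$ it is given by
\begin{equation}\label{eq:U}
f_i=\sum_j U^k_{ij}\ot\delta_j,\qquad\text{where}\quad U^0:=1_n,\quad U^k_{ij}:=\sum_\mu U^{k-1}_{i\mu}\ot v^k_{\mu j}.
\end{equation}
Each $U^k$ is a magic unitary over $A_k$. The inclusion is encoded by the maps
\[
T_{ij}:N\to N,\qquad T_{ij}(x):=nE_N(f_ixf_j),\qquad 1\leq i,j\leq n.
\]

\begin{lemma}\label{lem:basic}
In the situation above:
\begin{enumerate}[(i)]
\item $(\sqrt n f_i)_{i=1}^n$ is an orthonormal basis of $M$ as a right $N$-module, and $xf_j=\sum_if_iT_{ij}(x)$ for $x\in N$;
\item $T_{ij}(x)=\sum_lU^k_{il}\,x\,U^k_{jl}$ for $x\in A_k$;
\item the maps $T_{ij}$ extend to projections on $L^2(N)$ commuting with every $E_{A_k}$, and $T=(T_{ij})$ is a magic unitary.
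\end{enumerate}
\end{lemma}

\begin{proof}
We have $nE_N(f_if_j)=\delta_{i,j}1$. Hence the sum $\sum_if_iA_k$ has dimension $n\dim A_k$, and so it is equal to $B_k$. It follows that $y=\sum_inf_iE_N(f_iy)$ for $y\in\bigcup_kB_k$, and by continuity for all $y\in M$. This proves (i).

By \eqref{eq:U} we have $f_ixf_j=\sum_lU^k_{il}xU^k_{jl}\ot\delta_l$ for $x\in A_k$, which gives (ii). For fixed $i,j$, the maps $x\mapsto U^k_{il}xU^k_{jl}$, $1\leq l\leq n$, are mutually orthogonal projections on $L^2(A_k)$. Summing the formula in (ii) over $i$, or over $j$, gives $x$. Thus $T$ restricts to a magic unitary on each $L^2(A_k)$, and (iii) follows.
\end{proof}

\subsection{Gauge subgroups}

For an element $g\in\Gamma$ of finite order $d$, put $\zeta=e^{2\pi \mathrm{i}/d}$ and let $\gamma(g)$ be the $d\times d$ matrix with entries
\[
\gamma(g)_{ij}=\frac1d\sum_{k=0}^{d-1}\zeta^{(i-j)k}g^k\in\C[\Gamma].
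\]
Each of its rows and columns lists the spectral projections of $g$. Therefore the block diagonal matrix $\gamma:=\gamma(a)\oplus\gamma(b)\oplus1_{n-5}$ is a magic unitary. For $\sigma\in\Sym_n$, let $\gamma^\sigma$ be its conjugate by the permutation matrix of $\sigma$. Then
\begin{equation}\label{eq:gamma}
\gamma^\sigma=\sum_{g\in\{e,a,b,b^2\}}P^\sigma_g\ot g,
\end{equation}
where the $P_g^\sigma\in\Mat_n$ are mutually orthogonal projections with sum $1$, and $P_g^\sigma$ has rank one for $g\neq e$. So $\gamma^\sigma$ is a representation of the compact quantum group $\widehat\Gamma$ whose entries generate $\C[\Gamma]$. It realises $\widehat\Gamma$ as a quantum subgroup $\widehat\Gamma^\sigma$ of $\Sym_n^+$, which we call a \emph{gauge subgroup}.

\begin{lemma}\label{lem:generate}
The gauge subgroups topologically generate $\Sym_n^+$. In particular, if $Y\in\Mat_n^{\ot r}$ and $Y\ot1$ commutes with $(\gamma^\sigma)^{\ot r}$ for all $\sigma\in\Sym_n$, then $Y\in\mathcal F_r$.
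\end{lemma}

\begin{proof}
For $5\leq m\leq n$, let $\QG_m\subset\Sym_m^+$ be topologically generated by the $\widehat\Gamma^\sigma$ with $\sigma\in\Sym_m$. The character $a\mapsto-1$, $b\mapsto1$ sends $\gamma$ to the matrix of the transposition $(1\,2)$. Hence $\QG_m$ contains all transpositions of $\Sym_m$, and thus $\Sym_m$. As $\Gamma$ is not abelian, $\QG_5$ is not classical, so $\QG_5=\Sym_5^+$ by Theorem \ref{thm:generation}(i). Since $\QG_m\supset\QG_{m-1}$, induction and Theorem \ref{thm:generation}(ii) give $\QG_n=\Sym_n^+$.
\end{proof}

Fix a sequence $(\sigma_m)_{m\in\N}$ of period $n!$ which runs through all of $\Sym_n$, and recall the primes $p_m$ from \eqref{eq:primes}.

\begin{definition}\label{def:family}
For an admissible set $S\subset\N$, we denote by $N_S\subset M_S$ the inclusion associated with the sequence
\[
(Q_m,v^m):=\begin{cases}\big(\Mat_{p_m},\,(\id\ot\rho_{p_m})(\gamma^{\sigma_m})\big),&\text{if } m\in S,\\ (\C,1_n),&\text{if } m\notin S.\end{cases}
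\]
We write $d_k(S):=\prod_{m\in S,\,m\leq k}p_m$, so that $A_k=\Mat_{d_k(S)}$ and $d_k(S)\leq\Pi_k$.
\end{definition}

\section{The main result}\label{sec:main}

The proof of Theorem \ref{thmB} has three steps. We first compute the standard invariant. We then show that the finite dimensional subspaces of $L^2(N_S)$ which are almost invariant under the maps $T_{ij}$ are severely constrained. Finally, we observe that an isomorphism produces such subspaces. In the first two steps $S$ is a fixed admissible set, and we write $N\subset M$ for $N_S\subset M_S$.

\subsection{The standard invariant}

\begin{thm}\label{thm:TLJ}
The inclusion $N_S\subset M_S$ is an irreducible hyperfinite TLJ subfactor of index $n$.
\end{thm}

\begin{proof}
Fix $r\in\N$ and put $\Mat:=\Mat_n^{\ot r}$, $W_k:=(U^k)^{\ot r}$ and $w_k:=(v^k)^{\ot r}$. Since distinct legs commute, $W_k=W_{k-1}w_k$ in $\Mat\ot A_k$.

\smallskip
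\noindent\textbf{Reduction to matrices:} By Lemma \ref{lem:basic}(i), the vectors $n^{r/2}f_{j_r}\ot\cdots\ot f_{j_1}$ form an orthonormal basis of the right $N$-module $L^2(M)^{\ot_Nr}$. In this basis, the left action of $x\in N$ is the matrix $\alpha(x)\in\Mat\ot N$ with entries $T_{i_1j_1}\circ\cdots\circ T_{i_rj_r}(x)$. Therefore
\[
\End_{N\text{-}N}\big(L^2(M)^{\ot_Nr}\big)=\alpha(N)'\cap(\Mat\ot N).
\]
By Lemma \ref{lem:basic}(ii), $\alpha(x)=W_k(1\ot x)W_k^*$ for $x\in A_k$. So this relative commutant contains $\mathcal F_r\ot1$, and we claim that the two are equal.

Let $X\in\alpha(N)'\cap(\Mat\ot N)$. The element $X_k:=(\id\ot E_{A_k})(X)$ commutes with $W_k(1\ot A_k)W_k^*$. As $A_k$ is a factor, $X_k=W_k(Y_k\ot1)W_k^*$ for some $Y_k\in\Mat$ with $\|Y_k\|\leq\|X\|$. The equality $X_{k-1}=(\id\ot E_{A_{k-1}})(X_k)$ then reads
\begin{equation}\label{eq:recursion}
Y_{k-1}=\Phi_k(Y_k),\qquad\text{where}\quad\Phi_k(Y):=(\id\ot\tr)\big(w_k(Y\ot1)w_k^*\big).
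\end{equation}
Each $\Phi_k$ is a contraction of the Hilbert space $(\Mat,\|\cdot\|_{\HS})$ which fixes $\mathcal F_r$ pointwise. Hence it also preserves $\mathcal F_r^\perp$.

\smallskip
\noindent\textbf{Gauge averaging:} By \eqref{eq:gamma} we can write $(\gamma^\sigma)^{\ot r}=\sum_gP^\sigma_{r,g}\ot g$, a finite sum in which the $P^\sigma_{r,g}\in\Mat$ are mutually orthogonal projections with sum $1$. The map
\[
\mathbb E_\sigma(Y):=\sum_gP^\sigma_{r,g}YP^\sigma_{r,g}
\]
is the orthogonal projection onto the space of those $Y$ for which $Y\ot1$ commutes with $(\gamma^\sigma)^{\ot r}$. For $m\in S$ we have
\[
\Phi_m(Y)=\sum_{g,h}\tr\rho_{p_m}(gh^{-1})\,P^{\sigma_m}_{r,g}YP^{\sigma_m}_{r,h}.
\]
Thus \eqref{eq:character} gives $\|\Phi_m-\mathbb E_{\sigma_m}\|\to0$ as $m\to\infty$ in $S$.

A product of orthogonal projections preserves the norm of a vector only if each of them fixes that vector. By Lemma \ref{lem:generate} and finite dimensionality, there is therefore $\theta<1$ such that the product of all the $\mathbb E_\sigma$, taken in any order, has norm at most $\theta$ on $\mathcal F_r^\perp$. As $S$ is admissible, there are infinitely many disjoint intervals of $\N$ over which the product of the $\Phi_m$ has norm at most $(1+\theta)/2$ on $\mathcal F_r^\perp$. So for every $k$, the product $\Phi_{k+1}\cdots\Phi_m$ tends to $0$ on $\mathcal F_r^\perp$ as $m\to\infty$.

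Since $(Y_m)$ is bounded, \eqref{eq:recursion} now forces $Y_k\in\mathcal F_r$ for all $k$, and then $Y_k=Y_0$. Hence $X_k=Y_0\ot1$ for all $k$, and $X=Y_0\ot1$. This proves the claim.

\smallskip
\noindent\textbf{Conclusion:} We have established \eqref{eq:criterion}. For $r=1$ it says that the endomorphism algebra of the $N$-bimodule $L^2(M)$ has dimension $2$. So $L^2(N)$ occurs in $L^2(M)$ only once, that is, $N'\cap M=\C1$. In particular $M$ is a $\mathrm{II}_1$ factor, and $[M:N]=n$ by Lemma \ref{lem:basic}(i). By \eqref{eq:criterion}, the subfactor is TLJ.
\end{proof}

\subsection{Almost invariant subspaces}

For a finite dimensional subspace $V\subset L^2(N)$ with orthogonal projection $P_V$, define
\[
\partial(V):=\sum_{i,j=1}^n\|(1-P_V)T_{ij}P_V\|_{\HS}^2 .
\]
We will bound this quantity from below one leg at a time. For $m\in\N$, put
\[
H_m:=L^2(A_m)\ominus L^2(A_{m-1})=L^2(A_{m-1})\ot\big(L^2(Q_m)\ominus\C1\big).
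\]
This space is zero for $m\notin S$, and it reduces all the $T_{ij}$ by Lemma \ref{lem:basic}(iii). The next lemma is the heart of the argument. Its point is that the earlier legs cannot destroy the expansion produced by the $m$-th one.

\begin{lemma}\label{lem:oneleg}
Let $m\in S$ and let $V$ be a Hilbert space with $\dim V\cdot\dim A_{m-1}\leq(p_m-1)/4$. Then for every linear map $Z:V\to H_m$ and every contraction $c$ on $\C^n\ot V$,
\[
\|T(1\ot Z)-(1\ot Z)c\|_{\HS}\geq\frac{\kappa}{16}\|Z\|_{\HS}.
\]
\end{lemma}

\begin{proof}
We may assume that $\|Z\|_{\HS}=1$. Denote the left hand side by $\varepsilon$. Write $p=p_m$, $P_g=P_g^{\sigma_m}$, $K=L^2(A_{m-1})$ and $H=L^2(Q_m)\ominus\C1$, so that $H_m=K\ot H$. Let $\pi$ be the representation of $G_p$ on $H$ given by $\pi(g)y=\rho_p(g)y\rho_p(g)^*$. By Schur's lemma it has no non-zero invariant vectors.

\smallskip
\noindent\textbf{Factorising $T$:} For $x\in A_{m-1}$ and $y\in Q_m$, Lemma \ref{lem:basic}(ii) and \eqref{eq:U} give
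\[
T_{ij}(x\ot y)=\sum_{\mu,\nu}U^{m-1}_{i\mu}\,x\,U^{m-1}_{j\nu}\ot\big(v^m(1\ot y)(v^m)^*\big)_{\mu\nu}.
\]
By \eqref{eq:gamma}, $v^m(1\ot y)(v^m)^*=\sum_gP_g\ot\rho_p(g)y\rho_p(g)^*$. Hence on $\C^n\ot K\ot H$ we have
\begin{equation}\label{eq:factorisation}
T=L\,\Big(\sum_gP_g\ot1\ot\pi(g)\Big)\,L' .
\end{equation}
Here $L_{i\mu}$ is left multiplication by $U^{m-1}_{i\mu}$ on $K$, and $L'_{\nu j}$ is right multiplication by $U^{m-1}_{j\nu}$ on $K$. Thus $L$, $L^*$ and $L'$ are magic unitaries over $B(K)$, acting trivially on $H$.

\smallskip
\noindent\textbf{Tracing out the earlier legs:} For a linear map $X:\C^n\ot V\to\C^n\ot K\ot H$, consider the partial trace $\varrho(X):=\Tr_{\C^n\ot K}(XX^*)\in B(H)$. Put also $\varrho_0:=\Tr_K(ZZ^*)$. This is a positive operator on $H$ of trace $1$, and
\begin{equation}\label{eq:rank}
\operatorname{rank}\varrho_0\leq\dim V\cdot\dim K\leq(p-1)/4 .
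\end{equation}
Let $J$ be any magic unitary over $B(K)$ and $P\in\Mat_n$ a rank one projection. Then
\[
\Tr_{\C^n}(J^*PJ)=\sum_{j,\mu,\nu}P_{\mu\nu}J_{\mu j}J_{\nu j}=\sum_{j,\mu}P_{\mu\mu}J_{\mu j}=1_K .
\]
The partial trace is cyclic with respect to operators acting on $\C^n\ot K$, so
\begin{equation}\label{eq:marginal}
\varrho\big(PJ(1\ot Z)\big)=\Tr_{\C^n\ot K}\big(J^*PJ\,(1\ot ZZ^*)\big)=\varrho_0 .
\end{equation}

Now fix $g\in\{a,b\}$ and set
\[
X:=P_gL^*T(1\ot Z),\qquad X':=P_gL^*(1\ot Z)c ,
\]
so that $\|X-X'\|_{\HS}\leq\varepsilon$. By \eqref{eq:factorisation} we have $X=\pi(g)P_gL'(1\ot Z)$. Since $P_g$ has rank one and $cc^*\leq1$, formula \eqref{eq:marginal} yields
\[
\varrho(X)=\pi(g)\varrho_0\pi(g)^*,\qquad\varrho(X')\leq\varrho_0 .
\]
In particular $\|X\|_{\HS}=1$ and $\|X'\|_{\HS}\leq1$, whence
\[
\|\varrho(X)-\varrho(X')\|_1\leq\|XX^*-X'X'^*\|_1\leq2\varepsilon .
\]
This implies $\Tr\varrho(X')\geq1-2\varepsilon$, and so $\|\varrho_0-\varrho(X')\|_1=1-\Tr\varrho(X')\leq2\varepsilon$. Recall the Powers--St\o rmer inequality $\|x^{1/2}-y^{1/2}\|_{\HS}^2\leq\|x-y\|_1$ for positive $x,y$ (\cite{PS}). It shows that $\xi:=\varrho_0^{1/2}$ satisfies
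\begin{equation}\label{eq:almost}
\|\pi(g)\xi\pi(g)^*-\xi\|_{\HS}^2\leq4\varepsilon,\qquad g\in\{a,b\}.
\end{equation}

\smallskip
\noindent\textbf{Using expansion:} Let $y\in B(H)$ commute with $\pi(G_p)$. Each eigenspace of $y^*y$ is a subrepresentation of $\pi$, so it has dimension at least $(p-1)/2$ by Theorem \ref{thm:selberg}(ii). Thus $\|y\|^2\leq\frac2{p-1}\|y\|_{\HS}^2$. Together with \eqref{eq:rank} this gives
\[
|\Tr(\xi y)|^2\leq\|\xi\|_1^2\,\|y\|^2\leq\operatorname{rank}(\varrho_0)\,\|y\|^2\leq\tfrac12\|y\|_{\HS}^2 .
\]
Since $\|\xi\|_{\HS}=1$, the component of $\xi$ orthogonal to the commutant of $\pi(G_p)$ has squared norm at least $1/2$. Apply Theorem \ref{thm:selberg}(i) to this component and to the conjugation representation of $G_p$ on $(B(H),\|\cdot\|_{\HS})$. By \eqref{eq:almost} we get $8\varepsilon\geq\kappa/2$, as required.
\end{proof}

Summing over the legs, we obtain the estimate that we need. Put $C:=(16/\kappa)^2$.

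\begin{prop}\label{prop:expansion}
Let $k\geq0$ and let $V\subset L^2(N)$ be a subspace with $\dim V\leq\Pi_k^3$. Then
\[
\|(1-E_{A_k})P_V\|_{\HS}^2\leq C\,\partial(V).
\]
Consequently, $\dim V\leq d_k(S)^2+C\,\partial(V)$.
\end{prop}

\begin{proof}
Let $c$ be the compression of the unitary $T$ to $\C^n\ot V$. Let $z_m$ be the projection onto $H_m$ and $Z_m:=z_m|_V$. As $z_m$ commutes with $T_{ij}$, we have
\[
T_{ij}Z_m-Z_mc_{ij}=z_m(1-P_V)T_{ij}|_V .
\]
Hence $\sum_m\|T(1\ot Z_m)-(1\ot Z_m)c\|_{\HS}^2\leq\partial(V)$. For $m>k$, condition \eqref{eq:primes} gives
\[
\dim V\cdot\dim A_{m-1}\leq\Pi_k^3\,\Pi_{m-1}^2\leq\Pi_{m-1}^5\leq(p_m-1)/4 .
\]
So Lemma \ref{lem:oneleg} applies to all $m\in S$ with $m>k$, and
\[
\|(1-E_{A_k})P_V\|_{\HS}^2=\sum_{m>k}\|Z_m\|_{\HS}^2\leq C\,\partial(V).
\]
The second statement follows because $\dim V=\|P_V\|_{\HS}^2$ and $\|E_{A_k}P_V\|_{\HS}^2\leq\dim A_k$.
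\end{proof}

On the other hand, finite dimensional approximations of the inclusion give almost invariant subspaces.

\begin{lemma}\label{lem:ladder}
Let $(\mathcal D_k)$ be an increasing sequence of non-zero finite dimensional $*$-subalgebras of $M$, not necessarily unital, whose union is $\|\cdot\|_2$-dense. Put $\mathcal C_k:=\mathcal D_k\cap N$. Assume that $E_N(\mathcal D_k)=\mathcal C_k$, and that there is $\beta>0$ such that all minimal central projections of all $\mathcal C_k$ have trace at least $\beta$. Then
\[
\lim_{k\to\infty}\frac{\partial(\mathcal C_k)}{\dim\mathcal C_k}=0 .
\]
\end{lemma}

\begin{proof}
Let $x_{i,k}$ be the orthogonal projection of $f_i$ onto $\mathcal D_k$. Then $\|x_{i,k}\|\leq1$ and $\eta_k:=\max_i\|f_i-x_{i,k}\|_2\to0$. For a contraction $w\in\mathcal C_k$ we have $E_N(x_{i,k}wx_{j,k})\in\mathcal C_k$, so
\[
\|(1-P_{\mathcal C_k})T_{ij}(w)\|_2\leq n\|f_iwf_j-x_{i,k}wx_{j,k}\|_2\leq2n\eta_k .
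\]
Every full matrix algebra has an orthogonal basis of unitaries, given by the products of powers of the clock and shift matrices. Choosing such a basis in each simple summand, we obtain an orthogonal basis of $\mathcal C_k$ consisting of contractions $w$ with $\|w\|_2^2\geq\beta$. Computing the Hilbert--Schmidt norms in this basis gives $\partial(\mathcal C_k)\leq4n^4\beta^{-1}\eta_k^2\dim\mathcal C_k$.
\end{proof}

\subsection{Classification}

We can now complete the proof of Theorem \ref{thmB}.

\begin{thm}\label{thm:class}
Let $S,S'$ be admissible sets and $t>0$. Then $(N_S\subset M_S)^t\cong(N_{S'}\subset M_{S'})$ if and only if $S\triangle S'$ is finite and $t=d_k(S')/d_k(S)$ for all large $k$.
\end{thm}

\begin{proof}
We denote by $A_k\subset B_k$ the finite dimensional algebras associated with $S$.

\smallskip
\noindent\textbf{Sufficiency:} For $m\geq k$ we have $B_m=A_k\ot(Q_{k+1}\ot\cdots\ot Q_m\ot\C^n)$, and the embeddings \eqref{eq:embedding} act as the identity on the tensor factor $A_k$. Therefore
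\[
(N_S\subset M_S)\cong(N_{S_{>k}}\subset M_{S_{>k}})^{d_k(S)},\qquad\text{where } S_{>k}:=\{m\in S:m>k\}.
\]
The same holds for $S'$. If $S\triangle S'$ is finite, then $S_{>k}=S'_{>k}$ for large $k$, and the required isomorphism follows.

\smallskip
\noindent\textbf{Necessity:} Choose an integer $l\geq t$. As $d_k(S)$ divides $d_{k+1}(S)$, there is an increasing sequence of projections $q_k\in A_k\ot\Mat_l$ such that $q_k$ has rank $\lfloor td_k(S)\rfloor$ in this matrix algebra. Their supremum $q$ satisfies $(\tau\ot\Tr)(q)=t$, so it can be used to realise $(N_S\subset M_S)^t$. Set
\[
\mathcal C_k:=q_k(A_k\ot\Mat_l)q_k,\qquad\mathcal D_k:=q_k(B_k\ot\Mat_l)q_k .
\]
The $\mathcal D_k$ increase and their union is $\|\cdot\|_2$-dense in $q(M_S\ot\Mat_l)q$. The conditional expectation onto $q(N_S\ot\Mat_l)q$ maps $\mathcal D_k$ onto $\mathcal C_k\subset\mathcal D_k$. Finally, $\mathcal C_k$ is a full matrix algebra of dimension $\lfloor td_k(S)\rfloor^2$, and the normalised trace of its unit tends to $1$.

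An isomorphism of subfactors preserves the trace and the conditional expectation. We may thus regard $\mathcal C_k\subset\mathcal D_k$ as subalgebras of $N_{S'}\subset M_{S'}$, where for large $k$ they satisfy the assumptions of Lemma \ref{lem:ladder}. For large $k$ we also have $\dim\mathcal C_k\leq t^2\Pi_k^2\leq\Pi_k^3$. Proposition \ref{prop:expansion}, applied to $S'$, then gives
\[
(1-o(1))\,\lfloor td_k(S)\rfloor^2\leq d_k(S')^2 .
\]
Since $d_k(S)\to\infty$, this means that $\liminf_kd_k(S')/d_k(S)\geq t$.

We also have $(N_{S'}\subset M_{S'})^{1/t}\cong(N_S\subset M_S)$, and the same argument gives $\liminf_kd_k(S)/d_k(S')\geq1/t$. Hence $d_k(S')/d_k(S)$ converges to $t>0$. In passing from $k-1$ to $k$, this ratio is multiplied or divided by $p_k\geq5$ if $k\in S\triangle S'$, and is unchanged otherwise. So $S\triangle S'$ is finite, and the ratio is eventually equal to $t$.
\end{proof}

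\section{Properties of the subfactors}\label{sec:properties}

In this last section we draw two further consequences from Proposition \ref{prop:expansion}. As before, $S$ is an admissible set.

\subsection{Central sequences}

Central sequences of $M$ lying in $N$ were studied by Bisch (\cite{Bisch}), who used them to characterise the inclusions that absorb $R$ tensorially. In our examples they are all trivial.

\begin{prop}\label{prop:gap}
For every $x\in N_S$ we have
\[
\|x-\tau(x)1\|_2^2\leq Cn\sum_{j=1}^n\|xf_j-f_jx\|_2^2 .
\]
In particular, $M_S'\cap N_S^\omega=\C1$ for every free ultrafilter $\omega$.
\end{prop}

\begin{proof}
We may assume that $\|x\|_2=1$. We have $T_{ij}(x)-\delta_{i,j}x=nE_{N_S}(f_i(xf_j-f_jx))$. Moreover, $\sum_i\|nE_{N_S}(f_iy)\|_2^2=n\|y\|_2^2$ for $y\in M_S$, by Lemma \ref{lem:basic}(i). Hence $\partial(\C x)\leq n\sum_j\|xf_j-f_jx\|_2^2$. It remains to apply Proposition \ref{prop:expansion} with $k=0$ and $V=\C x$.
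\end{proof}

\subsection{Commuting squares}

We recall the standard construction (\cite[Chapter 5]{JS}). Start from a non-degenerate commuting square of finite dimensional algebras, formed by $\mathcal C_0\subset\mathcal D_0$ and $\mathcal C_1\subset\mathcal D_1$, with connected inclusions and the Markov trace. Iterating the basic construction for $\mathcal D_0\subset\mathcal D_1$ gives a ladder of commuting squares $\mathcal C_j\subset\mathcal D_j$, in which $(\mathcal C_j)$ is the Jones tower of $\mathcal C_0\subset\mathcal C_1$. The weak closures of the two unions form a hyperfinite subfactor.

\begin{prop}\label{prop:square}
The subfactor $N_S\subset M_S$ is not isomorphic to any subfactor obtained in this way.
\end{prop}

\begin{proof}
Suppose that it is. By the Perron--Frobenius theorem, applied to the inclusion matrix of $\mathcal C_0\subset\mathcal C_1$, the traces of the minimal central projections of the $\mathcal C_j$ are bounded away from $0$, and $\dim\mathcal C_{j+1}\leq\lambda\dim\mathcal C_j$ for some constant $\lambda$. Also $\dim\mathcal C_j\to\infty$. So for every large $k$ there is an index $j(k)$ with
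\[
2d_k(S)^2\leq\dim\mathcal C_{j(k)}\leq2\lambda\,d_k(S)^2\leq\Pi_k^3 ,
\]
and $j(k)\to\infty$. Proposition \ref{prop:expansion} gives $C\,\partial(\mathcal C_{j(k)})\geq\frac12\dim\mathcal C_{j(k)}$. This contradicts Lemma \ref{lem:ladder}.
\end{proof}

\begin{remark}
Almost every subset of $\N$ is admissible for the coin tossing measure. By Theorem \ref{thmB} and the zero--one law, no real valued Borel function of $S$ is a complete invariant of $N_S\subset M_S$ up to amplification and isomorphism.
\end{remark}

Our method gives integer indices only, and it does not determine at which indices hyperfinite TLJ subfactors exist. It also leaves open the following question.

\begin{quest}
Are there two non-isomorphic hyperfinite TLJ subfactors with the same index in the interval $(4,5)$, for instance at index $\|E_{10}\|^2$?
\end{quest}

\end{document}
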